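# Below Four Thirds: Approximating Graphic TSP and Shortest 1/2-Tours within 1.328

Claude

*Autonomous unpublished manuscript*

**Abstract.** The problem $\delta$-Tour of Frei, Ghazy, Hartmann, Hörsch, and Marx asks for a shortest closed route that passes within distance $\delta$ of all points of a graph with continuous edges. Its case $\delta=1/2$ is the Graphic Traveling Salesman Problem. The best known approximation ratio for Graphic TSP is $89/64$, and no analysis against the subtour relaxation can give a ratio below $4/3$. We show the following:

1. Graphic TSP admits a deterministic polynomial-time $1.328$-approximation algorithm.
2. Up to an arbitrarily small loss, approximating Graphic TSP reduces to graphs of bounded diameter.
3. The ratio $1.328$ also holds for $1/2$-Tour and for the path version of Graphic TSP.

## 1 Introduction

Regard every edge of a graph as a unit interval. Frei, Ghazy, Hartmann, Hörsch, and Marx [6] asked for a shortest closed route from which no point of any edge is farther than $\delta$. For $\delta=0$, this is the Chinese Postman Problem. For $\delta=1/2$, it is equivalent to *Graphic TSP*, where one seeks a shortest closed walk through all vertices of an unweighted graph. Their guarantees for all $\delta\in[1/2,33/40)$ are inherited from Graphic TSP. This problem is APX-hard even on cubic bipartite graphs [7]. How well can it be approximated?

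The ratio $3/2$ of Christofides [3] and Serdyukov [19] stood for over thirty years. Table 1 lists the later improvements. Each of them also bounds the integrality gap of the subtour relaxation. That gap is at least $4/3$ on graphic instances, as three long paths with common ends show, so $4/3$ is the limit of this line of analysis.

Smaller ratios are known for restricted classes, such as $5/4$ for cubic graphs [23] and $13/10$ for 4-regular 4-connected graphs [10]. For the path version, Traub and Vygen [21] obtained a ratio below the corresponding integrality gap of $3/2$.

**Table 1.** Approximation ratios for Graphic TSP on general graphs.

| Source | [3, 19] | [16] | [14] | [15] | [18] | [10] | Theorem 1.1 |
|---|---|---|---|---|---|---|---|
| Ratio | $3/2$ | $3/2-\varepsilon_0$ | $1.461$ | $13/9$ | $7/5$ | $89/64\approx1.391$ | $\mathbf{1.328}$ |

**Our Results.** Throughout, approximation algorithms are deterministic and run in polynomial time. Our main result passes below $4/3$ on all graphs.

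**Theorem 1.1 (Approximation Below 4/3).** *For every $\varepsilon>0$, Graphic TSP admits a $(1.3275+\varepsilon)$-approximation algorithm.*

We compare our tours with an optimal tour, so the theorem makes no claim about the integrality gap. The degree of the polynomial in the running time is a very large constant.

The first step of the proof applies to any approximation algorithm for the problem.

**Theorem 1.2 (Bounded Diameter Suffices).** *Let $\rho\ge1$. Suppose that, for every fixed $D$, Graphic TSP admits a $\rho$-approximation algorithm on graphs of diameter at most $D$. Then, for every $\varepsilon>0$, it admits a $(\rho+\varepsilon)$-approximation algorithm on all graphs.*

Known reductions transfer Theorem 1.1 to related problems.

**Corollary 1.3.** *Both $1/2$-Tour and Graphic $s$-$t$ Path TSP admit $1.328$-approximation algorithms. For $\delta\in(1/2,33/40)$, the problem $\delta$-Tour admits a $1.328/(2-2\delta)$-approximation algorithm.*

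Section 2 fixes the terminology. Section 3 states the main lemmas and credits the ideas they build on. Sections 4 and 5 contain the proofs.

## 2 Formal Definitions

**General Definitions.** The input graph $G$ is simple and connected and has $n$ vertices. Auxiliary multigraphs have no loops, and two parallel edges form a cycle. A multigraph or an edge set is *even* if all its degrees are even.

A *tour* is a closed walk visiting every vertex. By Euler's theorem, we may view it as a connected spanning even multigraph made of copies of edges of $G$. The minimum length of a tour is $\mathrm{OPT}(G)$, or simply $\mathrm{OPT}$. We use the following standard facts.

- A shortest tour uses each edge at most twice, and $\mathrm{OPT}\ge n$ if $n\ge2$.
- The optimum is additive over blocks and does not increase under contraction.
- A spanning even multigraph with $c$ components becomes a tour after adding $c-1$ suitable doubled edges.

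**Problem Related Definitions.** A *ring* is a closed walk in $G$ of length $\ell\ge4$. We regard it as an abstract cycle of $\ell$ *positions*, each of which *carries* a vertex of $G$. Distances between positions of a ring are measured on this cycle. Positions at distance $\ell/2$ are *antipodal*.

Two distinct positions of a ring form a *good pair* if one of the following holds:

- their distance is at most $\ell/2-1$;
- $\ell\le10$, and their vertices are joined by a walk in $G$ of length at most $3\ell/2-3$ that visits all vertices carried by the ring.

A *ring cover* is a family of rings that together carry every vertex. We write $k$ for its number of rings and $N$ for its number of positions. Two positions are *adjacent* if their vertices are adjacent in $G$. This defines a graph $G^+$ on the positions. It arises from $G$ by adding twins, so it is 2-connected whenever $G$ is.

A *link* is a pair of positions on different rings. It is *real* if the positions are adjacent, and *virtual* otherwise. A *port* is an end of a real link. The connected multigraph $M$ has the rings as vertices and the real links as edges.

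A *skeleton* on a set $\mathcal A$ of rings is a set $X$ of links such that the multigraph $(\mathcal A,X)$ is connected and bridgeless. A position $p$ is *live* if some cycle of this multigraph has exactly one link ending at $p$. No ring has exactly one live position. The *credit* of a ring $C$ of length $\ell$ is
$$
\operatorname{cr}(C)=\begin{cases}
2&\text{if $C$ has at least three live positions, or exactly two that form a good pair,}\\
1&\text{if $\ell$ is odd and $C$ has exactly two live positions, which do not form a good pair,}\\
0&\text{otherwise.}
\end{cases}
$$
Credits never decrease when a skeleton is extended.

A ring is *special* if it has antipodal positions $u,v$ and a third position $x$ such that

- exactly one link $g\in X$ ends at $x$,
- all other links of $X$ at this ring end at $u$ or $v$, and
- each of $u$ and $v$ is the end of a link that lies on a common cycle of the skeleton with $g$.

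Finally, the *loan* $\lambda(C)$ of a ring of length $\ell$ is $0$ for $\ell\in\{4,5,6,8,10\}$, is $1$ for odd $\ell\ge7$, and is $2$ for even $\ell\ge12$.

## 3 Overview of Results

### 3.1 Structural Results

Correcting the parities of even two vertices can cost a constant fraction of the optimum. The next lemma confines this difficulty to small pieces, which can be solved exactly. It implies Theorem 1.2.

**Lemma 3.1 (Hubs).** *For every integer $q\ge2$, there are a constant $r$ and a polynomial-time algorithm that contracts at most $3n/q$ edges of $G$ and finds, in the resulting graph $G'$, a nonempty set $H$ of at most $n/q+1$ vertices, called hubs, such that*

1. *every vertex is within distance $r$ of a hub, and*
2. *every component of $G'-H$ either is adjacent to exactly one hub, or is adjacent to exactly two hubs and has at most $r$ vertices.*

The idea that expensive parity correction reveals narrow parts of an instance appears in the work of Traub, Vygen, and Zenklusen [22]. Our proof uses, at many scales, the fact that a graph whose spanning trees have few leaves consists mostly of paths; compare Kleitman and West [11].

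Next, we remove two configurations. They are analogues of the contractible subgraphs used for 2-edge-connected spanning subgraphs, for instance in [8].

- **(R1)** A cycle of $G$ of length $4$, $6$, $8$, or $10$ with antipodal vertices $u,v$ that do not form a good pair, such that no other vertex of the cycle has a neighbor outside it.
- **(R2)** A ring of length $5$ carrying two distinct nonadjacent vertices all of whose neighbors are carried by the ring.

A graph is *reduced* if it is 2-connected, has more than ten vertices, and contains neither configuration.

**Lemma 3.2 (Reduced Graphs).** *Fix $\rho\ge1.3$, $D$, and $n_0$. A $\rho$-approximation algorithm for reduced graphs of diameter at most $D$ with at least $n_0$ vertices yields one for all graphs of diameter at most $D$.*

**Lemma 3.3 (Good Pairs).** *In a ring cover of a reduced graph, every ring $C$ with $\lambda(C)=0$ has at least two ports, and the good pairs form a connected graph on its ports.*

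We then turn skeletons into tours. The next lemma builds on the removable pairs and the uniform parity correction of Mömke and Svensson [14]. Our additions are a separate treatment of rings with few live positions and a count of components in two opposite vertex orders.

**Lemma 3.4 (Skeleton Lemma).** *Let $G$ have diameter at most $D$. Let $X$ be a skeleton on all $k\ge2$ rings of a ring cover, with $\nu$ virtual links and $\sigma$ special rings. In polynomial time, we can compute a tour of length at most*
$$
\frac13\Big(4N+2(|X|-k)-\sum_C\operatorname{cr}(C)-\sigma\Big)+2D\nu .
$$

A skeleton can always be extended so that credits and loans pay for the new links.

**Lemma 3.5 (Extension Lemma).** *Let $G$ be reduced, let $X$ be a skeleton on $\mathcal A\ne\emptyset$, let $K$ be the set of rings of a component of $M-\mathcal A$, and let $b$ be a position of $\mathcal A$ adjacent to $K$. In polynomial time, we can find a set $Y$ of real links, each with an end in $K$, such that $X\cup Y$ is a skeleton on $\mathcal A\cup K$ and*
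$$
2(|Y|-|K|)\le\sum_{C\in K}\big(\operatorname{cr}(C)+\lambda(C)\big).
$$
*Moreover, if no link of $X$ ends at $b$, then $b$ is live in $X\cup Y$.*

### 3.2 Approximation Algorithm

We begin with a ring cover whose size $N$ is at most slightly above $\mathrm{OPT}$. It comes from the approximation scheme for weighted triangle-free 2-matchings of Bosch-Calvo, Grandoni, Kobayashi, and Noguchi [1]. Starting from a cover without triangles is familiar from the 2-edge-connected spanning subgraph problem [12].

We then select a cyclic sequence of rings, the *spine*, whose removal from $M$ leaves components of bounded size. The other rings are *side rings*. Consecutive spine rings are joined by links. A few of these links are virtual, which is affordable because the diameter is bounded. Each spine ring has an *entry* and an *exit*, and we denote their distance by $d$.

We construct four tours.

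- The tour $T_1$ traverses all rings and connects them by doubled edges.
- The tour $T_2$ follows the spine and attaches the side rings by doubled edges.
- The tour $T_3$ comes from extending the spine to a skeleton.
- The tour $T_4$ discards the side rings and uses the following lemma.

**Lemma 3.6 (Small Components).** *Fix $L$. Let $U\subseteq V(G)$ be nonempty such that every component of $G-U$ has at most $L$ vertices, and let $Z$ be a closed walk of length $|Z|$ visiting all of $U$. In polynomial time, we can compute a tour of length at most $\mathrm{OPT}+0.37|U|+|Z|/2$.*

Routing through small components so as to connect the rest extends an idea behind the earmuffs of Sebő and Vygen [18]. The routes are chosen by the local search of Buchbinder and Feldman [2], which builds on [5], with a linear cost term as in [20]. We include its short analysis.

Up to a negligible error, each tour has length at most $\max\{N,\mathrm{OPT}\}$ plus one charge per ring. Table 2 lists the charges, where
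$$
\gamma(1)=2,\qquad\gamma(d)=1\ \text{ for }2\le d\le5,\qquad\gamma(d)=0\ \text{ otherwise.}
$$
With the weights in the last row, every ring has average charge at most $0.3275\,\ell$.

**Table 2.** The charge of a ring of length $\ell$ and loan $\lambda$.

| | $T_1$ | $T_2$ | $T_3$ | $T_4$ |
|---|---|---|---|---|
| side ring | $2$ | $2$ | $(\ell+\lambda)/3$ | $0$ |
| spine ring, $d=0$ | $2$ | $1$ | $\ell/3$ | $0.87$ |
| spine ring, $d\ge1$ | $2$ | $d-1$ | $(\ell-\gamma(d))/3$ | $0.87\ell-1.24(d-1)$ |
| weight | $0.125$ | $0.13$ | $0.6$ | $0.145$ |

## 4 Structural Results

After three preliminary propositions, we prove the lemmas of Section 3.1 in order.

### 4.1 General Observations

**Proposition 4.1.** *Let $O$ be a nonempty vertex set of even size in a cycle of length $\ell$. Some connected spanning multigraph made of edges of the cycle has odd degree exactly at $O$ and has at most $\ell+\lfloor\ell/2\rfloor-2$ edges. If $O$ consists of two vertices at distance $d$, then $\ell+d-2$ edges suffice.*

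*Proof.* The set $O$ cuts the cycle into arcs, which fall into two alternating classes. Double the edges of the shorter class, and then delete both copies of one doubled edge. ∎

In particular, every good pair is joined by a walk of length at most $3\ell/2-3$ through all vertices of its ring.

Call an edge set $A$ of a multigraph *variable* if $|F\cap A|$ is odd for some even edge set $F$.

**Proposition 4.2.** *Let $Q$ be a bridgeless multigraph. For each vertex, let a laminar family of variable sets of incident edges be given. In polynomial time, we can compute an explicit distribution on even sets $F\subseteq E(Q)$ such that each edge lies in $F$ with probability $2/3$, and $|F\cap A|$ is odd with probability $2/3$ for each given set $A$.*

*Proof.* Replace each vertex by the tree that represents its family, with a root and one further node for each set. Attach each incident edge to the node of the smallest set containing it, or to the root if there is none. The even sets of the new multigraph correspond bijectively to the even sets $F$ of $Q$. The edge from the node of $A$ to its parent is used exactly when $|F\cap A|$ is odd. Hence every edge lies in an even set, and the new multigraph is bridgeless.

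By Edmonds and Johnson [4] (see [17, Chapter 29]), the convex hull of the even sets is described by $0\le y\le1$ and
$$
y(B')-y(B\setminus B')\le|B'|-1\qquad\text{for every cut $B$ and every $B'\subseteq B$ of odd size.}
$$
The constant vector $2/3$ is feasible. For $|B'|=1$, this follows from $|B|\ge2$. For $|B'|\ge3$, it follows from $2|B'|/3\le|B'|-1$. Linear optimization over this polytope takes polynomial time [4], so we can decompose the vector into a convex combination of vertices in polynomial time [9]. ∎

Now let $Q$ be connected and bridgeless with at least two vertices. By [13], we can order the vertices of each block so that every vertex but the first has an earlier neighbor and every vertex but the last has a later neighbor. Fix such orders. For a vertex $v$ of a block, the edges of the block from $v$ to earlier vertices form a *fan*, provided there are any. So do those to later vertices.

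**Proposition 4.3.** *There are $2(|V(Q)|-1)$ fans. If $(V(Q),F)$ has $c$ components, where $F\subseteq E(Q)$, then at least $2(c-1)$ fans are disjoint from $F$.*

*Proof.* A block $B$ has $2(|V(B)|-1)$ fans, which gives the first statement. Let $F$ have $c_B$ components within $B$, so that $c-1=\sum_B(c_B-1)$. For each of these components that avoids the first vertex of $B$, the backward fan at its first vertex is disjoint from $F$. Last vertices and forward fans give another $c_B-1$ such fans. ∎

### 4.2 Bounding the Diameter

*Proof of Lemma 3.1.* Put $\beta=1/(224q^2)$. The algorithm works in rounds. It maintains an integer $h$ and a connected vertex set $Z$ such that every vertex is within distance $h$ of $Z$. Initially, $h=1$ and $Z=V(G)$.

**One round.** Let $\Lambda=2h/\beta$, and suppose that $|Z|\ge\Lambda$. From a rooted spanning tree of $G[Z]$, repeatedly cut off a lowest vertex that has at least $\Lambda$ remaining descendants, counting itself, together with these descendants. Add the fewer than $\Lambda$ leftover vertices to the last part. This partitions $Z$ into connected *pieces*, each with at least $\Lambda$ vertices and diameter less than $3\Lambda$.

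A breadth-first search from $Z$ extends the pieces to a partition of $V(G)$ into connected *cells* of diameter less than $4\Lambda$. There are at most $n/\Lambda$ cells. If $|Z|<\Lambda$ or there are at most two cells, then $G$ has diameter at most $8\Lambda$, and we finish with a single hub and no contraction.

Otherwise, let $\Gamma$ be the simple adjacency graph of the cells. Compute a spanning tree $R$ of $\Gamma$ whose number $m$ of leaves cannot be increased by exchanging one edge.

Suppose that $m\Lambda\ge2\beta n$. Keep the pieces of the non-leaf cells. For each edge of $R$ between two such cells, add a path with at most $2h$ inner vertices joining their pieces. The resulting set is connected and has size at most
$$
|Z|-m\Lambda+2hn/\Lambda\le|Z|-\beta n .
$$
Every vertex is within distance $5\Lambda$ of it. We start a new round with this set and $h=5\Lambda$.

This can happen at most $1/\beta$ times, so $\Lambda$ stays bounded in terms of $q$. It remains to treat a round with $m\Lambda<2\beta n$.

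**The last round.** Call a cell *plain* if all cells within distance two of it in $R$, including itself, have degree two in $R$.

*Claim. Every edge of $\Gamma$ at a plain cell belongs to $R$.*

Suppose that $v$ is plain and $vw\in E(\Gamma)\setminus E(R)$. Let the $v$-$w$ path in $R$ begin with $v,v',v''$. If $w$ is not a leaf, then $R+vw-vv'$ has more leaves than $R$. If $w$ is a leaf, then $w\ne v''$, and $R+vw-v'v''$ has more leaves. Both contradict the choice of $R$. ◁

Charge each non-plain cell to a nearest cell whose degree $a$ in $R$ is not two. That cell receives at most $1+2a$ charges. For $a\ge3$, we have $1+2a\le7(a-2)$, and the numbers $a-2$ of these cells sum to $m-2$. Hence there are at most $10m$ non-plain cells. The plain cells form at most $2m$ paths.

Number the cells consecutively along each of these paths. *Mark* the cells in one residue class modulo $q$, chosen so that the marked cells contain at most $n/q$ vertices in total. The $q-1$ cells between two consecutive marked cells of a path form a *tube*. The components of $\Gamma$ left after deleting all tubes and marked cells are *junctions*. We contract the following edges.

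1. A spanning tree of every marked cell. These trees have at most $n/q$ edges in total.
2. For every junction, a tree that lies in the cells of the junction and the adjacent marked cells, and meets each of them. At most $8\Lambda$ edges per cell suffice. Summed over all junctions, at most $10m+2m\cdot2q\le14qm$ cells are involved. This gives at most $112qm\Lambda<n/q$ edges.
3. For every tube with at least $4q^2\Lambda$ vertices, a shortest path through it between its two marked cells. Such a path has at most $4q\Lambda$ edges, so the total is at most $n/q$.

The hubs are the images of the marked cells and of the trees in step 2. There are at most $n/\Lambda\le n/q$ hubs, and every vertex is within distance $4q\Lambda$ of one. Each component of $G'-H$ lies in one junction or one tube. It is adjacent to a single hub unless it lies in a tube with fewer than $4q^2\Lambda$ vertices, and in that case it is adjacent to at most two. ∎

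*Proof of Theorem 1.2.* Apply Lemma 3.1 with $q\ge8/\varepsilon$. If a component $K$ of $G'-H$ is adjacent to just one hub $v$, then $G'[K\cup\{v\}]$ has diameter at most $2r$. We compute a $\rho$-approximate tour of this graph.

Now let $K$ be adjacent to two hubs. Consider the multisets of edges incident with $K$, with multiplicities at most two, in which every vertex of $K$ has even degree and is connected to a hub. In such a multiset, the two hubs have degrees of the same parity. For each parity, we find a smallest multiset by enumeration. For an edge between two hubs, the corresponding two alternatives are zero copies and one copy.

We choose one alternative for each such component and edge so that all hubs get even degree and the total size is minimum. This is a minimum-weight even subgraph problem in a multigraph on $H$, which is solvable in polynomial time for arbitrary weights [4].

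A shortest tour of $G'$ restricts to a tour of each graph $G'[K\cup\{v\}]$ above. Its remaining edges determine a feasible choice of parities and number at least the cost of that choice. Hence we have built a spanning even multigraph with at most $\rho\,\mathrm{OPT}(G')$ edges. Each component contains a hub, so at most $2n/q$ further edges give a tour of $G'$.

To return to $G$, add a spanning tree of each contracted set, and correct parities by doubling some of its edges. This costs at most $6n/q$. The total is at most $\rho\,\mathrm{OPT}(G)+8n/q$. ∎

### 4.3 Making a Graph Reduced

*Proof of Lemma 3.2.* Graphs with fewer than $\max\{n_0,11\}$ vertices are solved exactly. A graph with a cut vertex is split into its blocks. If (R1) or (R2) occurs on a vertex set $S$, we contract $S$ and recurse. No step increases the diameter, and there are $O(n)$ steps. It remains to show that a contraction preserves the ratio.

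Let $\ell$ be the length of the configuration. Put $\mu=\ell$ for (R1) and $\mu=4$ for (R2).

*Claim. Every tour has at least $\mu$ edges inside $S$.*

For (R2), count the edges at the two nonadjacent vertices. For (R1), let $I=S\setminus\{u,v\}$. In the tour, identify all vertices outside $I$ and delete loops. This gives a connected even multigraph on $\ell-1$ vertices, all of whose edges come from edges inside $S$. If it has fewer than $\ell$ edges, it is a cycle. Then $G$ has either a $u$-$v$ path with vertex set $S$ or, up to symmetry, a cycle with vertex set $I\cup\{u\}$.

The path has length $\ell-1\le3\ell/2-3$. Given the cycle, apply Proposition 4.1 to $u$ and a neighbor of $v$ in $I$, and append the edge to $v$. This walk has length at most $(\ell-1)+(\ell/2-1)-2+1=3\ell/2-3$. In both cases $u,v$ form a good pair, a contradiction. ◁

Thus $\mathrm{OPT}(G/S)\le\mathrm{OPT}(G)-\mu$. By Proposition 4.1, any tour of $G/S$ extends to a tour of $G$ with at most $\ell+\lfloor\ell/2\rfloor-2$ further edges; if no parity needs correcting, we add the ring itself. For $\ell=4,5,6,8,10$, this number is $4,5,7,10,13$, respectively. It is at most $1.3\mu$ in every case. ∎

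*Proof of Lemma 3.3.* Let $S$ be the set of vertices carried by $C$. Since $G$ is 2-connected and $2\le|S|<n$, at least two vertices of $S$ have neighbors outside $S$. All positions carrying such vertices are ports.

**Case 1: $\ell$ is even.** If two ports are not antipodal, they form a good pair, and every other port forms a good pair with at least one of them. Otherwise there are exactly two ports $u,v$, which are antipodal and carry different vertices. If $C$ is a cycle of $G$, they form a good pair because (R1) does not occur.

If $C$ is not a cycle of $G$, some position $x\notin\{u,v\}$ carries the same vertex as another position of $C$. Walk from $u$ to $v$ along the half of $C$ that avoids $x$. Visit the remaining positions other than $x$ by detours from $u$ and from $v$. This walk visits all of $S$ and has length $\ell/2+2(\ell/2-2)<3\ell/2-3$.

**Case 2: $\ell=5$.** Consecutive positions form good pairs, so we are done if the ports are consecutive on the ring. Otherwise we can write $C=p_0p_1p_2p_3p_4$, where $p_0$ is a port and $p_1,p_4$ are not. Since (R2) does not occur, the vertices of $p_1$ and $p_4$ are equal or adjacent. The sequences $p_0p_1p_4p_3p_2$ and $p_0p_4p_1p_2p_3$ therefore give walks of length at most $4$. Hence $p_0$ forms a good pair with every other port. ∎

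### 4.4 From Skeletons to Tours

*Proof of Lemma 3.4.* Call a ring *rich* if it has at least four live positions, and *poor* otherwise. Take the disjoint abstract cycles of all rings, add the links of $X$, and contract every poor ring to one vertex. Call the result $Q$. Every cycle of the skeleton extends to a cycle of $Q$ by arcs of rich rings. In particular, $Q$ is connected and bridgeless.

**A tour for each even set.** Let $F\subseteq E(Q)$ be even, and let $(V(Q),F)$ have $c$ components. For a poor ring $C$, let $O_C$ be the set of its positions at which an odd number of links of $F$ end. The links of $F$ decompose into cycles of the skeleton, so $O_C$ is empty or consists of two live positions.

If $O_C$ is empty, we traverse $C$. Otherwise, we take a walk between the two positions through all vertices of $C$. We use Proposition 4.1, or the walk from the definition of a good pair if it exists and is shorter. Let $\tau_C$ be the length of the chosen walk.

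These walks, the set $F$, and $c-1$ doubled edges of $Q$ connecting its components together form a tour of length
$$
|F|+2(c-1)+\sum_{C\text{ poor}}\tau_C ,\tag{1}
$$
if virtual links are counted as edges. Each link is used at most twice. Replacing virtual links by shortest paths therefore adds at most $2D\nu$.

**Choosing the distribution.** We draw $F$ using Proposition 4.2, with laminar families specified below. Every fan is then disjoint from $F$ with probability at most $1/3$. Call a fan *safe* if this probability is $0$.

Suppose that a fan contains edges $e,f$ such that $|F\cap\{e,f\}|$ is odd with probability $2/3$. Since this number has expectation $4/3$, it equals $2$ with probability $1/3$, and the fan is safe. Note also that $\{e,f\}$ is variable whenever the block has a third edge at the vertex of the fan. Indeed, some cycle contains $e$ and that third edge, and this cycle avoids $f$.

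Write $X(p)$ for the set of links ending at a position $p$. If $p$ is live and lies on a poor ring, then $X(p)$ is variable.

*Rich rings.* Let $p$ be a live position. Some path of $Q$ leaves the ring at $p$ and returns to it at another position. So the block containing the ring has at least three edges at $p$, and two of them lie in one fan. This pair is the only set in the family at $p$. Each rich ring thus has at least four safe fans.

*Poor rings that are not special.* We take the sets $X(p)$ for all live positions $p$.

*Special rings.* Let $u,v,x,g$ be as in the definition. The live positions are $u,v,x$, so the ring is poor. The block $B$ of $Q$ containing $g$ contains a link at $u$ and a link at $v$. We obtain one safe fan at this ring as follows.

- **(a)** Suppose that the fan of $g$ at this ring contains another link $e$, say with $e\in X(u)$. We take the sets $\{e,g\}$ and $X(u)\cup\{g\}$. The latter is variable, since every even set meets it and $X(v)$ with the same parity.
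- **(b)** Otherwise, all other links of $B$ at this ring lie in one fan. We take $X(u)$, $X(v)$, and $X(x)$. If two links of this fan end at the same position, we add that pair to the family. If not, the fan consists of exactly two links $e,f$. Since $F\cap E(B)$ is even, $|F\cap\{e,f\}|$ is then odd exactly when $g\in F$, so the fan is already safe.

*Claim. Every poor ring satisfies $\mathbb E[\tau_C]\le(4\ell-4-\operatorname{cr}(C))/3$.*

Without live positions, we have $\tau_C=\ell\le(4\ell-4)/3$.

With two live positions, $O_C$ is empty with probability $1/3$. When it is nonempty, $\tau_C\le(3\ell-4-\operatorname{cr}(C))/2$ by Proposition 4.1 and the definition of credit. Averaging gives the bound.

With three live positions, first exclude case (a). Each live position lies in $O_C$ with probability $2/3$, so each of the three pairs occurs with probability $1/3$. The three distances sum to at most $\ell$. Hence $\mathbb E[\tau_C]\le\ell+\ell/3-2$, as required.

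In case (a), each of $x$ and $v$ lies in $O_C$ with probability $2/3$. Let $\theta=\Pr[O_C=\emptyset]$. The pairs $\{u,v\}$ and $\{u,x\}$ then have probability $1/3-\theta$ each, and $\{v,x\}$ has probability $1/3+\theta$. Let $a\ge1$ be the distance between $u$ and $x$. The distances of the three pairs are $\ell/2$, $a$, and $\ell/2-a$, so
$$
\mathbb E[\tau_C]\le\ell+\Big(\frac13-\theta\Big)\Big(\frac\ell2+a-4\Big)+\Big(\frac13+\theta\Big)\Big(\frac\ell2-a-2\Big)
=\frac{4\ell}3-2+\theta(2-2a)\le\frac{4\ell}3-2 .
$$
This proves the claim. ◁

**Summing up.** We have $\mathbb E|F|=\frac23|E(Q)|$. By Proposition 4.3, the expectation of $2(c-1)$ is at most $\frac23|V(Q)|$ minus one third of the number of safe fans. In the expectation of (1), the links therefore contribute $\frac23|X|$. A rich ring contributes at most
$$
\tfrac23\ell+\tfrac23\ell-\tfrac43=(4\ell-2-\operatorname{cr}(C))/3 .
$$
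A poor ring contributes at most $\frac23+\mathbb E[\tau_C]\le(4\ell-2-\operatorname{cr}(C))/3$, and a special ring saves a further $1/3$. The best set $F$ in the support of the distribution gives the stated bound. ∎

### 4.5 Extending a Skeleton

*Proof of Lemma 3.5.* We use induction on $|K|$. An *ear* is a path or cycle of $M$ that starts at the position $b$, passes through one or more distinct rings of $K$, and ends at a position of $\mathcal A$ other than $b$.

Adding an ear to $X$ gives a skeleton, since the ear is a cycle or is closed to a cycle by a path of $X$. If no link of $X$ ends at $b$, this cycle makes $b$ live. If the ear enters and leaves one of its inner rings at different positions, both become live.

*Claim. Some ear enters and leaves one of its inner rings at different positions.*

Let $u$ be a position adjacent to $b$ on a ring $C\in K$. An *escape* is a path in $M$ from $C$ to $\mathcal A$ whose inner rings lie in $K\setminus\{C\}$. If some escape starts at a position other than $u$ and ends at a position other than $b$, we prepend the link $bu$ and are done.

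Suppose there is no such escape. Since $G^+-u$ is connected, some escape $P$ starts at a position other than $u$, and it must end at $b$. Since $G^+-b$ is connected, some escape $P'$ ends at a position other than $b$, and it must start at $u$. These paths share no inner ring, as otherwise some escape would begin like $P$ and end like $P'$. The reverse of $P$ followed by $P'$ is the required ear. ◁

Take such an ear, and let it enter the ring $C$ at $p$ and leave it at $p'\ne p$. We arrange that eventually $\operatorname{cr}(C)+\lambda(C)\ge2$.

**Case 1: $\lambda(C)>0$.** We add the ear. Then $C$ has two live positions, which suffices.

**Case 2: $\lambda(C)=0$, and a port $x\notin\{p,p'\}$ of $C$ is adjacent to a ring of $K$ outside the ear.** We add the ear. No link ends at $x$ yet. Among the remaining components of $K$, we first treat one adjacent to $x$, with $x$ in the role of $b$. By induction, $x$ becomes a third live position of $C$.

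**Case 3: neither case applies.** Label $p$ as *left* and $p'$ as *right*. Label any other port of $C$ as left if it is adjacent to $b$ or to an inner ring preceding $C$ on the ear, and as right otherwise. Every right port is then adjacent to an inner ring following $C$, or to a position of $\mathcal A$ other than $b$. By Lemma 3.3, some left port and some right port form a good pair. We reroute the ear through these two ports, skipping inner rings where necessary, and add the new ear. Now $\operatorname{cr}(C)=2$.

In every case, the added ear has one more link than it has inner rings. It thus contributes $2$ to $2(|Y|-|K|)$, which is paid for by $C$. Applying the induction hypothesis to the remaining components of $K$, one after another, completes the proof. ∎

## 5 Approximation Algorithm

Until the proof of Theorem 1.1, let $G$ be a reduced graph of diameter at most $D$, and let $L\ge2$ be a fixed integer.

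### 5.1 Computing a Ring Cover

A *triangle-free 2-matching* is an edge set of maximum degree at most two that contains no cycle of length three.

**Theorem 5.1** ([1, Theorem 1]). *For every fixed $\eta>0$, a deterministic polynomial-time algorithm finds, in a simple graph with nonnegative edge weights, a triangle-free 2-matching of at least $1-\eta$ times the maximum weight.*

**Lemma 5.2.** *In polynomial time, we can compute a ring cover with $N\le\mathrm{OPT}+n/L+4L$ in which at least two rings have more than $L$ positions.*

*Proof.* Put $W=D+4$. In the complete graph on $V(G)$, give the edge $uv$ the weight $W-\operatorname{dist}_G(u,v)$. Shortcutting a shortest tour gives a Hamiltonian cycle of weight at least $Wn-\mathrm{OPT}$. Apply Theorem 5.1 with $\eta=1/(WL)$.

Let the resulting 2-matching have $\pi$ path components, including isolated vertices, and let its edges have total distance $\Delta$. It has $n-\pi$ edges, so
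$$
W(n-\pi)-\Delta\ge Wn-\mathrm{OPT}-n/L,\qquad\text{that is,}\qquad\Delta+W\pi\le\mathrm{OPT}+n/L .
$$
Replace its edges by shortest paths in $G$. Every cycle becomes a ring. Close each path by a shortest path between its ends, and add four steps back and forth along an edge. This costs at most $W$ per path. Finally, add two arbitrary rings of length $2L$. ∎

### 5.2 The Spine

A set of rings is *large* if it has more than $L$ positions, and *small* otherwise. We construct the spine $C_1,\dots,C_s$, together with an entry $u_i$ and an exit $v_i$ on each $C_i$. The ring $C_1$ and its entry are arbitrary. Each $C_i$ is chosen in a large component $K_i$ of $M-\{C_1,\dots,C_{i-1}\}$.

The small components of $K_i-C_i$ are the *side components* of $C_i$. Let $W_i$ consist of the positions of $C_i$ and of its side components. We continue according to the size of $W_i$.

- If $|W_i|>L$, we call $C_i$ *exceptional* and call all its positions *forward*. We choose $v_i$ next to $u_i$ on the ring. If $M-\{C_1,\dots,C_i\}$ has a large component, we choose $C_{i+1}$ and $u_{i+1}$ arbitrarily in one. Otherwise we stop with $s=i$.
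- If $|W_i|\le L$, then $K_i-C_i$ has a large component. A position of $C_i$ is *forward* if it is adjacent to such a component. Among the forward positions other than $u_i$, we choose $v_i$ nearest to $u_i$. If $u_i$ is the only forward position, we set $v_i=u_i$. We let $u_{i+1}$ be a position adjacent to $v_i$ in a large component of $K_i-C_i$, and let $C_{i+1}$ be its ring.

Let $d_i$ be the distance between $u_i$ and $v_i$. The *spine links* are $v_iu_{i+1}$, with indices modulo $s$. Every ring with more than $L$ positions is on the spine, so $s\ge2$. The spine links thus form a cycle, which is a skeleton on the spine rings.

The sets $W_i$ partition the positions, so there are at most $N/L$ exceptional rings. Only the spine link following an exceptional ring can be virtual. Hence the number $\nu$ of virtual spine links is at most $N/L$.

**Proposition 5.3.** *If a position $p\in W_i$ is adjacent to a position of $W_j$ with $j>i$, then $p$ is a forward position of $C_i$.*

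*Proof.* The set $W_j$ lies in $K_j$, and hence in a large component of $M-\{C_1,\dots,C_i\}$. The side components of $C_i$ are other components of this multigraph. Thus $p$ lies on $C_i$, and it is forward by definition. ∎

We now show that each of the four tours has length at most
$$
\max\{N,\mathrm{OPT}\}+(\text{sum of its charges in Table 2})+2DN/L .\tag{2}
$$

### 5.3 The First Two Tours

Traversing all rings and connecting them by doubled edges gives a tour $T_1$ of length at most $N+2k$.

For $T_2$, we walk through all vertices of each spine ring, from its entry to its exit. This takes $\ell$ steps if $d=0$, and $\ell+d-2$ steps otherwise, by Proposition 4.1. Together with the next spine link, the cost is $\ell+1$ or $\ell+d-1$, respectively. Each side ring is traversed and attached at cost at most $\ell+2$. The virtual links add at most $D\nu$. So both tours satisfy (2).

### 5.4 The Third Tour

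We extend the spine links to a skeleton on all rings. Call a spine ring $C_i$ *critical* if its length is $2d_i\le10$ and $u_i,v_i$ do not form a good pair. The positions of a critical ring other than $u_i$ and $v_i$ are its *middle positions*.

A critical ring has $d_i\ge2$, so it is not exceptional. By the choice of $v_i$, none of its middle positions is forward. Proposition 5.3 therefore gives the following property.

> **(∗)** Outside its own ring, a middle position of $C_i$ is adjacent only to side components of $C_i$ and to forward positions of earlier spine rings.

By Lemma 3.3, some middle position of $C_i$ is a port. We say that $C_i$ has *type I* if a middle position is adjacent to a side component, and *type II* otherwise.

First, add all side components one at a time, using Lemma 3.5. For a ring of type I, begin with a side component adjacent to a middle position $x$, and take $b=x$. By (∗), no link ends at $x$ at that moment. Hence $x$ becomes live. The entry and exit are live as well, so the ring has credit $2$.

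Second, for every ring $C_i$ of type II, add one real link $g$ from a middle port $x$ to an earlier spine ring.

*Claim. In the resulting skeleton $X$, every ring of type II is special.*

No link added in the first step ends at a middle position of such a ring. By (∗), each link added in the second step ends at a forward position of the earlier ring. Hence $g$ is the only link at a middle position of $C_i$. Together with the two arcs of the spine cycle between its rings, $g$ forms one cycle using the spine link at $u_i$ and one using the spine link at $v_i$. ◁

Define the *gain* of a spine ring as its credit, except that a ring of type II has gain $1$. This accounts for its credit $2$, one unit for being special, and the cost $2$ of its extra link. Every spine ring has gain at least $\gamma(d)$:

- If $d=1$, its entry and exit are live and form a good pair.
- If $2\le d\le5$, its entry and exit are live. They form a good pair, or the ring has odd length, or the ring is critical. The gain is at least $1$ in each case.
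- For other values of $d$, the gain is nonnegative.

The spine has as many links as rings. Summing the inequalities of Lemma 3.5 therefore gives
$$
2(|X|-k)-\sum_C\operatorname{cr}(C)-\sigma\le\sum_{C\text{ side ring}}\lambda(C)-\sum_{i=1}^s\gamma(d_i).
$$
Lemma 3.4 now yields a tour $T_3$ satisfying (2).

### 5.5 The Fourth Tour

*Proof of Lemma 3.6.* An *excursion* is a walk of positive length with both ends, and no inner vertex, in $U$. We define *items* of two kinds, each with polynomially many *options*.

- Each component of $G-U$ is an item. An option is a family of at most $L$ excursions, each of length at most $L^2+2$, that together visit the whole component.
- Each pair of distinct vertices of $U$ is an item. Its options are the empty family and one fixed shortest path between the two vertices.

The *cost* of an option is the total length of its walks. For a collection $S$ of options, consider the graph on $U$ that joins the two ends of each of their walks. Let $h(S)$ be its number of components minus one. The function $-h$ is monotone and submodular, because the rank function of a graphic matroid is.

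*Claim. There is a choice $S^*$ of one option per item with cost at most $\mathrm{OPT}$ and $h(S^*)=0$.*

Cut a shortest tour into excursions. Each meets at most one component of $G-U$ and uses each edge at most twice, so its length is at most $L^2+2$. For each component, keep one excursion through each of its vertices. For each remaining excursion with distinct ends, choose the path option of that pair. The cost does not increase, and the graph on $U$ is connected. ◁

Let $r=100$. A *state* assigns to every item an option and a color from $\{1,\dots,r\}$. Let $c$ be its cost. For a color set $J$, let $S_J$ consist of the chosen options with colors in $J$. Let $h_j$ be the average of $h(S_J)$ over all $J$ of size $j$. Define
$$
\alpha_j=(1+1/r)^{j-r-1}\qquad\text{and}\qquad\Phi=c+\sum_{j=1}^r\frac{\alpha_j}{j}\,h_j .
$$
As long as changing the option and color of one item decreases $\Phi$, we make such a change. The potential is nonnegative, polynomially bounded, and an integer multiple of a fixed rational number. So we reach a local minimum in polynomial time.

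At this minimum, consider replacing the option $o_i$ of item $i$ by its option $o_i^*$ in $S^*$, with a uniformly random color. Fix $J$ with $|J|=j$. By submodularity, the expected change of $h(S_J)$ is at most
$$
\big(h(S_J-o_i)-h(S_J)\big)+\frac jr\big(h(S_J+o_i^*)-h(S_J)\big).
$$
We sum over all items and use submodularity again. The first terms sum to at most $\sum_{\chi\in J}\big(h(S_{J\setminus\{\chi\}})-h(S_J)\big)$. The second terms sum to at most $-\frac jr h(S_J)$, because $h(S^*)=0$. Averaged over $J$, the total is at most $j(h_{j-1}-h_j)-\frac jr h_j$.

None of these replacements decreases $\Phi$. Since $\alpha_{j+1}=(1+1/r)\alpha_j$ and $\alpha_{r+1}=1$, we obtain
$$
0\le\mathrm{OPT}-c+\sum_{j=1}^r\big(\alpha_jh_{j-1}-\alpha_{j+1}h_j\big)=\mathrm{OPT}-c+\alpha_1h_0-h_r .
$$
Here $h_0=|U|-1$ and $\alpha_1=1.01^{-100}<0.37$. Therefore $c+h_r\le\mathrm{OPT}+0.37|U|$.

The chosen walks form a multigraph on $V(G)$ with $c$ edges and at most $h_r+1$ components, each meeting $U$. We connect it with at most $h_r$ edges of $Z$. All vertices of odd degree now lie on $Z$. If there are any, cut $Z$ at one occurrence of each. Either alternating class of the resulting segments corrects all parities, and the shorter class has length at most $|Z|/2$. ∎

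To obtain $T_4$, let $U$ consist of the vertices carried by entries and forward positions. For a component of $G-U$, choose one position for each of its vertices. These positions induce a connected subgraph of $G^+$, and none is forward. By Proposition 5.3, they lie in a single set $W_i$. If $C_i$ is not exceptional, then $|W_i|\le L$. If it is exceptional, they avoid $C_i$ and so lie in one side component. Thus every component of $G-U$ has at most $L$ vertices.

The closed walk $Z$ follows the spine links, with virtual links replaced by shortest paths. Inside a spine ring, it proceeds as follows.

- If $d=0$, the entry is the only forward position, and $Z$ takes no step. The ring contributes at most $1$ to $|U|$, and its spine link contributes $1$ to $|Z|$. The charge is $0.37+0.5=0.87$.
- If $d\ge1$, then $Z$ follows an arc of length $\ell-d$ from the entry to the exit. Every forward position other than the entry has distance at least $d$ from the entry. So this arc contains all forward positions, and the ring contributes at most $\ell-2d+2$ to $|U|$. Including the spine link, the charge is
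$$
0.37(\ell-2d+2)+0.5(\ell-d+1)=0.87\ell-1.24(d-1).
$$

The virtual links add at most $D\nu$ to $|Z|$. Lemma 3.6 thus gives a tour $T_4$ satisfying (2).

### 5.6 Combining the Tours

*Proof of Theorem 1.1.* We return the shortest of the four tours. Its length is at most their average with the weights $0.125$, $0.13$, $0.6$, and $0.145$, which sum to one.

*Claim. Every ring of length $\ell$ has average charge at most $0.3275\,\ell$.*

For a side ring, the average is $0.2\ell+0.51+0.2\lambda$. We need $0.51+0.2\lambda\le0.1275\ell$. This holds for $\lambda=0$, $1$, and $2$, because then $\ell\ge4$, $7$, and $12$, respectively.

For a spine ring with $d=0$, the average is $0.2\ell+0.50615$. This is at most $0.3275\ell$ because $\ell\ge4$.

For a spine ring with $d\ge1$, the average is
$$
0.32615\,\ell+\big(0.25-0.2\gamma(d)-0.0498(d-1)\big).
$$
The bracket is negative for $d=1$, at most $0.0002$ for $2\le d\le5$, and at most $0.001$ for $d\ge6$. In all cases it is at most $0.00135\ell$. ◁

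Suppose that $n\ge4L^2$. Lemma 5.2 then gives $N\le(1+2/L)\,\mathrm{OPT}$. By (2) and the claim, the returned tour has length at most
$$
(1.3275+2D/L)(1+2/L)\,\mathrm{OPT}.
$$
For every fixed $D$, we can choose $L$ so that this is at most $(1.3275+\varepsilon/2)\,\mathrm{OPT}$. Lemma 3.2 extends the guarantee to all graphs of diameter at most $D$. Theorem 1.2 then gives the ratio $1.3275+\varepsilon$ on all graphs. ∎

*Proof of Corollary 1.3.* Let $n\ge3$, and let $V_1$ be the set of vertices of degree one. By [6, Section 5.3], a shortest $1/2$-tour has length $\mathrm{OPT}(G-V_1)+|V_1|$, and every tour of $G-V_1$ extends to a $1/2$-tour at additional cost $|V_1|$. So Theorem 1.1 applies with the same ratio.

For $\delta\in(1/2,33/40)$, every $1/2$-tour is a $\delta$-tour. By [6, Section 5.4], a shortest $1/2$-tour is at most $1/(2-2\delta)$ times as long as a shortest $\delta$-tour.

Finally, by [22, Corollary 3], an $\alpha$-approximation algorithm for Graphic TSP with $\alpha>1$ yields an $(\alpha+\varepsilon)$-approximation algorithm for the path version, for every $\varepsilon>0$. ∎
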